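# Large Deviations and Free Entropy of Non-Gaussian Wigner Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare tuples of Wigner matrices with Gaussian tuples on the exponential scale $N^2$. Suppose that the log-density of the entries, relative to the Gaussian law, has Hessian at most $\varepsilon$. We show that on conjugation-invariant events of operator norm at most $R\asymp\varepsilon^{-1/2}$, the likelihood ratio is asymptotically an explicit function of the covariance of the tuple. This gives the exact large deviation rate of the spectral measure at every measure supported in $[-R,R]$, the corresponding result for the circular law, and an interpretation of Voiculescu's free entropy as a rate function for non-Gaussian matrices. For real non-Gaussian entries, we also show that the formula fails at some compactly supported measure.

## 1. Introduction

The limiting joint distribution of independent Wigner matrices remembers only the variances of their entries. Finer statistics remember more. Gurrola-Viramontes and Mingo [14] showed that the $1/N$ correction to the joint law of Wigner matrices and their transposes is governed by the second and fourth cumulants of the entries. Mingo and Muñoz George [21] showed that the fluctuation moments of order $r$ involve the cumulants up to order $2r$. Formally, the generating function of all fluctuation moments is the free energy $N^{-2}\log\mathbb E\exp(N\operatorname{Tr}V(W))$. The end point of this line of work is therefore a question about large deviations: how likely is it that Wigner matrices have a prescribed distribution which is not semi-circular?

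For one Gaussian matrix the answer is the theorem of Ben Arous and Guionnet [4], whose rate function is built from Voiculescu's free entropy [22]. Ginibre matrices were treated in [5, 18]. These proofs start from the explicit joint density of the eigenvalues. For other entries with Gaussian tails, Guionnet and Zeitouni [13] proved upper bounds of order $e^{-cN^2}$, but finding the rate is a long-standing problem; see the survey [11] and the recent account in [15]. The well-developed non-Gaussian theories concern slower speeds: $N$ for the largest eigenvalue [12], and $N^{1+\alpha/2}$ for stretched exponential tails [6]. In physics, Cugliandolo, Kurchan, Parisi and Ritort [10], and later Hartnoll, Mazenc and Shi [17], argued diagrammatically that matrices of Ising spins at high temperature behave like matrices uniformly distributed on a sphere. Our formulas have the form that this suggests.

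We solve the problem for entry laws in a $C^2$ neighbourhood of the Gaussian, at all distributions with a given norm bound. The target distribution need not be close to the semi-circle law, and no regularity is required of it. In fact we estimate the likelihood ratio itself, uniformly. The result therefore applies to complex eigenvalues, which are not continuous functions of the moments. It also applies to several matrices, where even the Gaussian large deviation problem is unresolved [20].

The likelihood ratio is an integral over the orthogonal or unitary group. Concentration on these groups is the usual tool for such integrals when the potential is a small trace polynomial, as in Collins, Guionnet and Maurel-Segala [9]. Our potential acts entry by entry, and its Hessian on the group is not small. We repair this by passing to its Pasch–Hausdorff envelope in the trace norm. We then remove one entry from the potential, as in the cavity method, and prove that this entry becomes Gaussian. That step uses Stein's method, in the spirit of Chatterjee's second order Poincaré inequality [8].

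### 1.1. Wigner matrices

Let $\mathbb F=\mathbb R$, $\beta=1$, $G_N=SO(N)$, or else $\mathbb F=\mathbb C$, $\beta=2$, $G_N=SU(N)$. Fix $d\ge1$ and signs $\omega_1,\dots,\omega_d$, all equal to $+1$ when $\beta=2$. Let $\mathcal M_N$ be the space of tuples $X=(X_1,\dots,X_d)$ of $N\times N$ matrices over $\mathbb F$ with $X_j^*=\omega_jX_j$. Put $\|X\|=\max_j\|X_j\|$ and
$$x_{uv}=\sqrt N\,\big((X_j)_{uv}\big)_{j\le d}\in\mathbb F^d .$$
Then $x_{vu}=x_{uv}^\dagger$, where $x^\dagger=(\omega_j\bar x_j)_j$. We regard $\mathbb F^d$ as a real Euclidean space.

The *Gaussian tuple* has the law $\mathbb Q_N$ with density proportional to $\exp(-\frac{\beta N}4\sum_j\operatorname{Tr}X_j^*X_j)$. Let $\gamma$ be the law of $x_{12}$ under $\mathbb Q_N$.

**Definition 1.1.** Let $\varepsilon>0$. A function $h\in C^2(\mathbb F^d)$ is *$\varepsilon$-regular* if $\|\nabla^2h\|\le\varepsilon$ everywhere, $h(x^\dagger)=h(x)$, and, when $\beta=2$, $h(ix)=h(x)$.

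A random $W\in\mathcal M_N$ is an *$\varepsilon$-regular Wigner tuple* if the $x_{uv}$, $u\le v$, are independent and:

- for $u<v$ they have law $\nu=e^h\gamma$, with $h$ $\varepsilon$-regular;
- for $u=v$ they have density $e^{h_0}$ relative to their law under $\mathbb Q_N$, with $h_0$ continuous and $h_0(x)=o(|x|^2)$ at infinity.

The functions $h$ and $h_0$ do not depend on $N$.

**Remark 1.2.** For one real symmetric matrix, the condition on $\nu$ says that $\nu=e^{-U}dx$ with $|U''-1|\le\varepsilon$. No moments have to match and no symmetry is needed.

A complex Wigner matrix with real pseudo-variance $r^2\neq0$, as in [14], can be written $aX_1+ia'X_2$ with $X_1$ real symmetric and $X_2$ real antisymmetric. The case $\beta=1$ therefore covers the joint distribution of such matrices and their transposes, when the pair $(X_1,X_2)$ is $\varepsilon$-regular.

### 1.2. Statement of results

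Let $\operatorname{tr}$ be the normalized trace. The covariance of $X\in\mathcal M_N$ is the $d\times d$ matrix
$$S(X)_{jk}=\operatorname{tr}(X_jX_k^*)-\operatorname{tr}(X_j)\operatorname{tr}(X_k^*).$$
For $S\ge0$, let $\gamma_S$ be the image of $\gamma$ under $S^{1/2}$. Let $\mathcal P(S)$ be the set of laws on $\mathbb F^d$ with the same real moments of orders one and two as $\gamma_S$. Writing $\operatorname{KL}$ for relative entropy, we put
$$\Lambda_h(S)=\sup_{p\in\mathcal P(S)}\Big\{\int h\,dp-\operatorname{KL}(p\mid\gamma_S)\Big\}.\tag{1.1}$$
When $\nu=e^h\gamma$ and $S$ is invertible, this equals
$$\Lambda_h(S)=\tfrac\beta2(\operatorname{Tr}S-d-\log\det S)-J_0(S),\qquad J_0(S)=\inf_{p\in\mathcal P(S)}\operatorname{KL}(p\mid\nu).\tag{1.2}$$

Let $L_N(X)$ be the average, over the conjugates $OXO^*$ with $O\in G_N$, of the density of the law of $W$ relative to $\mathbb Q_N$. For every conjugation-invariant Borel set $B$,
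$$\mathbb P(W\in B)=\int_BL_N\,d\mathbb Q_N .$$
In all the statements below, $c>0$ is a constant depending only on $d$.

**Theorem 1.3.** *Let $W$ be an $\varepsilon$-regular Wigner tuple and let $\varepsilon R^2\le c$. Then*
$$\lim_{N\to\infty}\ \sup_{\|X\|\le R}\Big|\frac1{N^2}\log L_N(X)-\frac12\Lambda_h(S(X))\Big|=0 .$$

For a compactly supported probability measure $\mu$ on $\mathbb C$, let $m(\mu)$ be its mean, and put
$$s(\mu)=\int|z-m(\mu)|^2d\mu,\qquad \Sigma(\mu)=\iint\log|z-z'|\,d\mu\,d\mu .$$
Let $\mu_X$ be the empirical eigenvalue measure of a matrix $X$, and let $\operatorname{dist}$ be the bounded Lipschitz distance. We say that random measures $\mu_N$ *have rate $I$ at $\mu$* if the upper and lower limits in $N$ of
$$N^{-2}\log\mathbb P(\operatorname{dist}(\mu_N,\mu)<\delta)$$
both tend to $-I$ as $\delta\to0$. All rate functions below are $+\infty$ when $\Sigma(\mu)=-\infty$.

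**Theorem 1.4.** *Let $W$ be a single self-adjoint $\varepsilon$-regular Wigner matrix, and let $R\ge1$ with $\varepsilon R^2\le c$. Put $J(s)=\inf\{\operatorname{KL}(p\mid\nu):\operatorname{Var}p=s\}$ if $\beta=1$, and $J=J_0$ if $\beta=2$. Define*
$$I(\mu)=-\frac\beta2\Sigma(\mu)+\frac\beta4\log s(\mu)+\frac\beta4m(\mu)^2-\frac\beta8+\frac12J(s(\mu)).$$

*(i) The measures $\mu_W$ have rate $I(\mu)$ at every $\mu$ supported in $[-R,R]$.*

*(ii) Conditionally on $\|W\|\le R$, they satisfy the full large deviation principle at speed $N^2$. The good rate function is $I_0-\min I_0$ on the probability measures on $[-R,R]$, where $I_0$ is $I$ with $J_0$ in place of $J$.*

*(iii) If $\beta=1$ and $\nu$ is not Gaussian, there is a compactly supported $\mu$ such that*
$$\lim_{\delta\to0}\liminf_{N\to\infty}N^{-2}\log\mathbb P(\operatorname{dist}(\mu_W,\mu)<\delta)>-I(\mu).$$

**Theorem 1.5.** *Let $A=N^{-1/2}(a_{uv})$ have i.i.d. complex entries with law $\nu_1=\pi^{-1}e^{k(z)-|z|^2}d^2z$. Assume that $k\in C^2$, $k(iz)=k(z)$, $k(z)=o(|z|^2)$ and $\|\nabla^2k\|\le\varepsilon$. Let $R\ge6$ with $\varepsilon R^2\le c$. Then, at every $\mu$ supported in $\{|z|\le R\}$, the measures $\mu_A$ have rate*
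$$|m(\mu)|^2-\Sigma(\mu)-\frac14+\frac12\inf_{t>0}\Big\{\log\frac{(s(\mu)+t)^2-|\rho|^2}{2t}+J_1(s(\mu)+t,\rho)\Big\}.$$
*Here $\rho=\int(z-m(\mu))^2d\mu$, and $J_1(s,\rho)$ is the infimum of $\operatorname{KL}(p\mid\nu_1\otimes\nu_1)$ over the laws $p$ of centred pairs $(a,a')$ with*
$$\mathbb E|a|^2=\mathbb E|a'|^2=s,\qquad \mathbb E\,aa'=\rho,\qquad \mathbb E\,a^2=\mathbb E\,a'^2=\mathbb E\,a\overline{a'}=0 .$$

For the law $\tau$ of a self-adjoint non-commutative $d$-tuple, let $\Gamma_R(\tau;n,\delta)$ be the set of tuples of norm at most $R$ whose moments of degree at most $n$ are within $\delta$ of those of $\tau$. Let $\chi_R(\tau)$ be the microstates free entropy of [22], and let $S(\tau)$ be the covariance matrix of $\tau$.

**Corollary 1.6.** *Let $\beta=2$ in Theorem 1.3. For every $\tau$,*
$$\inf_{n,\delta}\limsup_{N\to\infty}\frac1{N^2}\log\mathbb P\big(W\in\Gamma_R(\tau;n,\delta)\big)=\chi_R(\tau)-\frac12\sum_j\tau(x_j^2)-\frac d2\log2\pi+\frac12\Lambda_h(S(\tau)).$$

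### 1.3. Outline of the paper

In **§2** we collect the tools we need. In **§3** we replace the Gibbs measure on $G_N$ by an exponentially close measure of positive curvature. In **§4** we find the law of one entry under this measure and prove Theorem 1.3. In **§5** we deduce the rate functions, and **§6** contains some remarks.

## 2. Preliminaries

### 2.1. The orbital integral

On $\mathcal M_N$ we use the inner product $\langle X,Y\rangle=\sum_j\operatorname{Re}\operatorname{Tr}X_j^*Y_j$, its norm $\|\cdot\|_2$, and the trace norm $\|X\|_1=\sum_j\operatorname{Tr}|X_j|$. Thus $|\langle X,Y\rangle|\le\|X\|\,\|Y\|_1$. For an $\varepsilon$-regular $h$, put
$$H_h(X)=\sum_{u<v}h(x_{uv}),\qquad Z_h(X)=\int_{G_N}e^{H_h(OXO^*)}\,dO,$$
where $dO$ is the Haar probability measure. Define $\Psi_h(X)\in\mathcal M_N$ to have zero diagonal and off-diagonal entries $N^{-1/2}\nabla h(x_{uv})$. Then
$$\nabla H_h=\tfrac N2\Psi_h,\qquad\|\Psi_h(X)-\Psi_h(Y)\|_2\le\varepsilon\|X-Y\|_2 .\tag{2.1}$$

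We shall use three reductions.

*The diagonal.* For every $\eta>0$,
$$\Big|\sum_uh_0(x_{uu})\Big|\le\eta N\|X\|_2^2+C_\eta N .\tag{2.2}$$
The same bound therefore holds for $|\log L_N(X)-\log Z_h(X)|$.

*Scaling.* Replacing $(X,h,\varepsilon)$ by $(X/R,\,h(R\,\cdot),\,\varepsilon R^2)$ changes neither $Z_h(X)$ nor $\Lambda_h(S(X))$.

*Smoothing.* Convolve $h$ with a radial mollifier of radius $\eta$. The result is smooth and $\varepsilon$-regular, has bounded third derivatives, and differs from $h$ by at most $\varepsilon\eta^2$. So $N^{-2}\log Z_h$ and $\Lambda_h$ change by at most $\varepsilon\eta^2$.

### 2.2. The function $\Lambda_h$

A change of variables gives
$$\Lambda_h(S)=\sup_{p\in\mathcal P(\mathrm{Id})}\Big\{\int h(S^{1/2}x)\,dp-\operatorname{KL}(p\mid\gamma)\Big\}.$$
For singular $S$, one inequality follows by projecting onto the range of $S$, and the other by adding independent Gaussian coordinates. The linear part of $h$ integrates to zero, and $|\nabla h(x)-\nabla h(0)|\le\varepsilon|x|$. Hence
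$$|\Lambda_h(S)-\Lambda_h(S')|\le C\varepsilon\,\|S^{1/2}-S'^{1/2}\|\,(\|S\|+\|S'\|)^{1/2}.\tag{2.3}$$
In particular $\Lambda_h$ is continuous, and $|\Lambda_h(S)-h(0)|\le C\varepsilon\|S\|$.

### 2.3. Calculus on the group

Give $G_N$ the Hilbert–Schmidt metric. For $A$ in its Lie algebra, put
$$\partial_Af(O)=N^{-1/2}\tfrac{d}{dt}\big|_{t=0}f(e^{tA}O).$$
Write $\partial_a$ for the derivatives along an orthonormal basis, and $\Gamma(f,g)=\sum_a\partial_af\,\partial_ag$. Let $|\partial^kf|$ be the pointwise supremum of $|\partial_{A_1}\cdots\partial_{A_k}f|$ over unit vectors $A_i$. Since left translations are isometries, $\partial_A$ commutes with $\sum_a\partial_a^2$, and
$$\partial_A\Gamma(f,g)=\Gamma(\partial_Af,g)+\Gamma(f,\partial_Ag).\tag{2.4}$$

The Ricci curvature of $G_N$ is at least $(N-2)/4$ [2, Appendix F]. Let $N\ge20$, and let $F$ be smooth, with second derivative at most $N/10$ along every unit speed geodesic $t\mapsto e^{tA}O$. By the Bakry–Émery criterion [3], the probability measure proportional to $e^FdO$ satisfies $\operatorname{Ent}(f^2)\le16\,\mathbb E|\partial f|^2$. Herbst's argument and the Aida–Stroock inequality [1] then give
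$$\mathbb P(f-\mathbb Ef>r)\le\exp\Big(-\frac{r^2}{16\sup|\partial f|^2}\Big),\qquad\|f-\mathbb Ef\|_{L^q}\le\sqrt{8q}\,\big\||\partial f|\big\|_{L^q}\quad(q\ge2).\tag{2.5}$$
These inequalities persist when $F$ is a uniform limit of such functions.

### 2.4. Log-gases

Let $\Omega$ be $\mathbb R$, $\mathbb C$ or a compact interval. Let $V$ be continuous on $\Omega$, with $V(z)\ge a|z|^2-C$ for some $a>0$. Consider the unnormalized measures
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\,e^{-N\sum_iV(\lambda_i)}\,d\lambda\quad\text{on }\Omega^N .$$
Under them, the empirical measure satisfies the large deviation upper and lower bounds at speed $N^2$, with the functional
$$\int V\,d\mu-\tfrac\beta2\Sigma(\mu),\tag{2.6}$$
which has compact level sets. See [2, §2.6.1] and [16], and [7] for intervals. After normalization, the rate function of a Gaussian self-adjoint matrix is $\frac\beta4\int x^2d\mu-\frac\beta2\Sigma(\mu)-\frac{3\beta}8$. That of a complex Ginibre matrix is $\int|z|^2d\mu-\Sigma(\mu)-\frac34$.

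## 3. Basic calculations: reduction to positive curvature

In §3 and §4 we take $R=1$. We fix $X$ with $\|X\|\le1$, write $W=OXO^*$, and regard the entries $x_{uv}$ of $\sqrt NW$ as functions on $G_N$. In this section $C$ depends only on $d$. For unit vectors $A,B,B'$, expanding the commutators gives
$$\|\partial_A\sqrt NW\|_2\le2\sqrt d,\qquad\|\partial_B\partial_A\sqrt NW\|_1\le\frac{4d}{\sqrt N},\qquad\|\partial_{B'}\partial_B\partial_A\sqrt NW\|_1\le\frac{8d}N.\tag{3.1}$$

The Hessian of $H_h$ on the group thus contains a term of size $N\|\Psi_h\|$. At some points of an orbit, $\|\Psi_h\|$ may be of order $\sqrt N$. The following construction removes this difficulty.

**Definition 3.1.** Put $\kappa=60\sqrt d$. For an $\varepsilon$-regular $g$ and $Y\in\mathcal M_N$, let
$$K(Y)=H_g(Y)-\tfrac{\varepsilon N}2\|Y\|_2^2,\qquad\widetilde K(Y)=\sup_{Y'\in\mathcal M_N}\big\{K(Y')-\kappa\varepsilon N\|Y'-Y\|_1\big\},$$
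and let $\widetilde H_g(Y)=\widetilde K(Y)+\frac{\varepsilon N}2\|Y\|_2^2$. Let $P$, $\widetilde P$, $P^\circ$, $\widetilde P^\circ$ be the probability measures on $G_N$ whose log-densities are, up to constants,
$$H_g(W),\qquad\widetilde H_g(W),\qquad H_g(W)-g(x_{12}),\qquad\widetilde H_g(W)-g(x_{12}).$$
Let $\mathcal G=\{O:\|\Psi_g(W)\|\le\kappa\varepsilon\}$.

**Lemma 3.2.** *The function $\widetilde K$ is finite, concave, and $\kappa\varepsilon N$-Lipschitz for $\|\cdot\|_1$. We have $\widetilde H_g\ge H_g$ everywhere, and $\widetilde H_g(W)=H_g(W)$ on $\mathcal G$.*

*Proof.* By (2.1) the Hessian of $K$ is at most $-\varepsilon N/2$, so the supremum is finite. The expression in braces is jointly concave in $(Y,Y')$ and is $\kappa\varepsilon N$-Lipschitz in $Y$. Both properties pass to the supremum. Taking $Y'=Y$ gives $\widetilde K\ge K$.

On $\mathcal G$ we have $\|\nabla K(W)\|\le\frac N2\kappa\varepsilon+\varepsilon N\le\kappa\varepsilon N$. Concavity then gives $K(Y')\le K(W)+\kappa\varepsilon N\|Y'-W\|_1$ for all $Y'$, so $\widetilde K(W)=K(W)$. ∎

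**Lemma 3.3.** *Let $h$ be $\varepsilon$-regular with $\varepsilon\le c$, and let $N$ be large. There is a vector $b=b(X)\in\mathbb F^d$, with $b^\dagger=b$, $|b-\nabla h(0)|\le\sqrt{2d}\,\varepsilon$, and $b=0$ when $\beta=2$, such that the following hold for $g=h-\langle b,\cdot\rangle$.*

*(i) Both $\widetilde P$ and $\widetilde P^\circ$ satisfy (2.5), and $b=\mathbb E_{\widetilde P}\nabla h(x_{12})$.*

*(ii) The set $\mathcal G^c$ has probability at most $e^{-N/2}$ under each of the four measures. The total variation distances between $P$ and $\widetilde P$, and between $P^\circ$ and $\widetilde P^\circ$, are at most $e^{-N/2}$.*

*Proof.* First let $b$ be any vector satisfying the stated constraints. Then
$$|\nabla g(x)|\le C\varepsilon(1+|x|),\qquad|g(x)-g(0)|\le C\varepsilon(1+|x|^2).\tag{3.2}$$
On the orbit of $X$, the functions $\widetilde H_g$ and $\widetilde K$ differ by a constant. Mollifying $\widetilde K$ on $\mathcal M_N$ preserves its concavity and its Lipschitz constant. By (3.1), the mollified function has second derivative at most $4d\kappa\varepsilon N$ along unit speed geodesics. By (3.1), (3.2) and $|x_{12}|\le\sqrt{dN}$, the second derivative of $g(x_{12})$ is at most $C\varepsilon N$ in absolute value. So for small $c$, (2.5) holds for $\widetilde P$ and $\widetilde P^\circ$.

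We now choose $b$. Under $\widetilde P$, the law of $W$ is invariant under conjugation by even permutations. Hence all $x_{uv}$ with $u\ne v$ have the same law, and $\mathbb E|x_{12}|^2\le dN/(N-1)\le2d$.

Suppose $\beta=1$. Then $b\mapsto\mathbb E_{\widetilde P}\nabla h(x_{12})$ maps the set $\{b=b^\dagger,\ |b-\nabla h(0)|\le\sqrt{2d}\,\varepsilon\}$ into itself. It is continuous, because $\widetilde K$ is finite and convex in $b$, and uniformly Lipschitz in $Y$. We take for $b$ a Brouwer fixed point.

Suppose $\beta=2$, and take $b=0$. Invariance under conjugation by $\operatorname{diag}(i,1,\dots,1)$ gives $\mathbb E_{\widetilde P}\nabla h(x_{12})=0$. This proves (i).

With this choice $\mathbb E_{\widetilde P}\Psi_g=0$. For unit vectors $y,y'\in\mathbb F^N$, the function $f=\operatorname{Re}\,y^*(\Psi_g)_jy'$ has $|\partial f|\le2\sqrt d\,\varepsilon/\sqrt N$. Applying (2.5) on a $\frac14$-net of the sphere gives
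$$\widetilde P(\mathcal G^c)\le d\,9^{4N}\exp\Big(-\frac{\kappa^2N}{256\,d}\Big)\le e^{-N}.$$
The oscillation of $g(x_{12})$ is at most $C\varepsilon N$, so $\widetilde P^\circ(\mathcal G^c)\le e^{-N/2}$. Finally, Lemma 3.2 shows that $P\ge\widetilde P$ and $P^\circ\ge\widetilde P^\circ$ on subsets of $\mathcal G$. This gives the rest of (ii). ∎

Since $b^\dagger=b$, the difference $H_h(Y)-H_g(Y)$ is a linear combination of the sums of the off-diagonal entries of the $Y_j$. Hence
$$|H_h(Y)-H_g(Y)|\le C|b|N^{3/2}\|Y\|.\tag{3.3}$$

The envelope also controls the effect of large eigenvalues. We state this for general $R$, with $b(X)$ defined by scaling.

**Corollary 3.4.** *Let $\varepsilon R^2\le c$, $\|X\|\le R$, and $N$ be large. For every $Y\in\mathcal M_N$,*
$$\big|\log Z_h(X+Y)-\log Z_h(X)\big|\le C\varepsilon N\big(R\|Y\|_1+\|Y\|_2^2\big)+C|b(X)|N^{3/2}(R+\|Y\|_2)+1 .$$

*Proof.* Scale to $R=1$. Put $Y'=OYO^*$ and $\mathcal E=C\varepsilon N(\|Y\|_1+\|Y\|_2^2)$. By Lemma 3.2,
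$$H_g(W+Y')\le\widetilde H_g(W+Y')\le\widetilde H_g(W)+\mathcal E .$$
On $\mathcal G$, Taylor's formula and (2.1) give $H_g(W+Y')\ge H_g(W)-\mathcal E$. By Lemma 3.3, the integrals $\int_{\mathcal G}e^{H_g}\le\int e^{H_g}\le\int e^{\widetilde H_g}$ are within a factor $2$ of one another. Now use (3.3) to pass from $g$ to $h$. ∎

## 4. The asymptotics of the orbital integral

In Lemmas 4.1–4.3, $h$ is smooth and $\varepsilon$-regular with $\varepsilon\le c$, and has bounded third derivatives. Constants may depend on the bound for these derivatives, but the threshold $c$ does not. We take any sequence $X=X^{(N)}$ with $\|X\|\le1$, and let $g$ be as in Lemma 3.3. Throughout, $N$ may run along a subsequence.

### 4.1. Removing one entry

Put $H^\circ=H_g(W)-g(x_{12})=\sum_eg(x_e)$. Here and below, $e$ runs over the pairs $u<v$ other than $(1,2)$. The operator
$$\mathcal Lf=\sum_a\partial_a^2f+\Gamma(H^\circ,f)$$
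generates a Markov semigroup $T_t$ which is symmetric in $L^2(P^\circ)$. Fix $\lambda\in\mathbb F^d$, and put
$$\xi=\langle\lambda,x_{12}\rangle,\qquad u_t=T_t\xi .$$
By (3.1), $|\xi|\le C\sqrt N$, $|\partial\xi|\le C$ and $|\partial^2\xi|\le CN^{-1/2}$.

In this subsection, expectations and $L^q$ norms refer to $P^\circ$. By Lemma 3.3, for smooth $f$ and $q\ge2$,
$$\|f-\mathbb Ef\|_{L^q}\le C\sqrt q\,\Big(\big\||\partial f|\big\|_{L^q}+e^{-N/(2q)}\sup(|f|+|\partial f|)\Big).\tag{4.1}$$

**Lemma 4.1.** *Fix $T>0$ and let $q=\log N$. For $t\le T$, the functions $|\partial u_t|$ and $|\partial^2u_t|$ are bounded by $e^{C_T\sqrt N}$, and*
$$\big\||\partial u_t|\big\|_{L^q}\le C_T,\qquad\big\||\partial^2u_t|\big\|_{L^q}\le N^{-1/2}e^{C_T\sqrt{\log N}} .$$

*Proof.* Put $\zeta=1+\|\Psi_g\|$. It is bounded on $\mathcal G$. By (3.2), $\zeta\le1+\|\Psi_g\|_2\le C\sqrt N$ everywhere. Deleting the $(1,2)$ and $(2,1)$ entries of $\Psi_g$ at most doubles its norm. The chain rule and (3.1) therefore give $|\partial^2H^\circ|\le C\zeta$.

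We claim that, for unit vectors $A,B$ and any smooth $u$,
$$|\Gamma(\partial_B\partial_AH^\circ,u)|\le C\max_e|\Gamma(x_e,u)|+CN^{-1/2}\zeta\,|\partial u| .\tag{4.2}$$
At a given point, let $V$ be the Lie algebra element with coordinates $\partial_au$. At that point $\Gamma(f,u)=\partial_Vf$ for every $f$, and $\|V\|_2=|\partial u|$. Expand $\partial_V\partial_B\partial_AH^\circ$ by the chain rule. The term
$$\sum_e\nabla^3g(x_e)[\partial_Vx_e,\partial_Bx_e,\partial_Ax_e]$$
is at most $C\max_e|\partial_Vx_e|$, by the Cauchy–Schwarz inequality. The three terms containing $\nabla^2g$ are $O(N^{-1/2}\|V\|_2)$ by (3.1). The term containing $\nabla g$ is at most $C\sqrt N\|\Psi_g\|\cdot N^{-1}\|V\|_2$, by the last bound in (3.1). This proves (4.2). The first bound in (3.1), applied to $V$, also gives
$$\sum_e|\Gamma(x_e,u)|^2\le C|\partial u|^2 .\tag{4.3}$$

Differentiating the equation $\frac d{dt}u_t=\mathcal Lu_t$ with the help of (2.4), we get
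$$\begin{aligned}(\tfrac d{dt}-\mathcal L)\,\partial_Au_t&=\Gamma(\partial_AH^\circ,u_t),\\(\tfrac d{dt}-\mathcal L)\,\partial_B\partial_Au_t&=\Gamma(\partial_BH^\circ,\partial_Au_t)+\Gamma(\partial_AH^\circ,\partial_Bu_t)+\Gamma(\partial_B\partial_AH^\circ,u_t).\end{aligned}$$
Put $M_t=\max_e|\Gamma(x_e,u_t)|$. Duhamel's formula and the positivity of $T_t$ give the pointwise bounds
$$|\partial u_t|\le C+C\int_0^tT_{t-s}\big(\zeta|\partial u_s|\big)\,ds,\tag{4.4}$$
$$|\partial^2u_t|\le\frac C{\sqrt N}+C\int_0^tT_{t-s}\Big(\zeta|\partial^2u_s|+\frac{\zeta|\partial u_s|}{\sqrt N}+M_s\Big)ds .\tag{4.5}$$

Since $\zeta\le C\sqrt N$ and $M_s\le C|\partial u_s|$, Gronwall's lemma gives the uniform bounds $e^{C_T\sqrt N}$. Now $e^{C_T\sqrt N}e^{-N/(2q)}$ is smaller than any power of $N$. So when we take $L^q$ norms, we may replace $\zeta$ by a constant and drop the last term of (4.1), at the cost of an error $O(N^{-1})$. As $T_t$ is a contraction on $L^q$, (4.4) gives $\||\partial u_t|\|_{L^q}\le C_T$.

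It remains to control $M_s$. The measure $P^\circ$ and the function $u_s$ are invariant under the even permutations which fix $1$ and $2$. Under these permutations, every pair $e$ has an orbit of size at least $N-2$. This is where we use that $(1,2)$ has been removed. By (4.3),
$$\mathbb E|\Gamma(x_e,u_s)|^2\le C_T/N .$$
By (2.4) and (3.1), each coordinate of $\Gamma(x_e,u_s)$ has gradient at most $C(|\partial^2u_s|+N^{-1/2}|\partial u_s|)$. Put $a(s)=\||\partial^2u_s|\|_{L^q}$. Then (4.1) and $N^{2/q}=e^2$ give
$$\|M_s\|_{L^q}\le N^{2/q}\max_e\|\Gamma(x_e,u_s)\|_{L^q}\le C_T\sqrt q\,\big(a(s)+N^{-1/2}\big).$$
Substituting in (4.5), we obtain
$$a(t)\le C_T\sqrt q\,\Big(N^{-1/2}+\int_0^ta(s)\,ds\Big).$$
Gronwall's lemma finishes the proof. ∎

**Lemma 4.2.** *Under $P^\circ$, the laws of $x_{12}-\mathbb Ex_{12}$ are tight, and every limit point is Gaussian, possibly degenerate.*

*Proof.* Put $\bar\xi=\xi-\mathbb E\xi$. By (4.1), $\operatorname{Var}\xi\le C$, which gives tightness. Fix $T$. By (4.1) and Lemma 4.1, for $t\le T$,
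$$\tfrac d{dt}\operatorname{Var}u_t=-2\,\mathbb E|\partial u_t|^2\le-2c_1\operatorname{Var}u_t+o(1).$$
Hence $\|u_T-\mathbb E\xi\|_{L^2}\le Ce^{-c_1T}+o(1)$, with $c_1>0$ and $C$ independent of $T$.

The gradient of $\Gamma(u_t,\xi)$ is at most $C(|\partial^2u_t|+N^{-1/2}|\partial u_t|)$. So (4.1) and Lemma 4.1 show that $\operatorname{Var}\Gamma(u_t,\xi)\to0$, uniformly for $t\le T$. Put $v=\int_0^T\mathbb E\,\Gamma(u_t,\xi)\,dt$. For a smooth $\varphi$ with bounded derivative, integration by parts gives
$$\mathbb E\big[(\xi-u_T)\varphi(\bar\xi)\big]=\int_0^T\mathbb E\big[\Gamma(u_t,\xi)\varphi'(\bar\xi)\big]dt=v\,\mathbb E\varphi'(\bar\xi)+o(1).$$
The choice $\varphi(y)=y$ shows that $v=\operatorname{Var}\xi+O(e^{-c_1T})+o(1)$. Letting $N\to\infty$ and then $T\to\infty$, we find
$$\mathbb E[\bar\xi\varphi(\bar\xi)]-\operatorname{Var}(\xi)\,\mathbb E\varphi'(\bar\xi)\to0 .$$
With $\varphi(y)=e^{i\alpha y}$, this says that the characteristic function of any limit point of $\bar\xi$ solves the Gaussian differential equation. Since $\lambda$ was arbitrary, the lemma follows. ∎

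### 4.2. The leading term

**Lemma 4.3.** *Suppose that $S(X^{(N)})\to S$. Then the supremum in (1.1) is attained at a unique $p$, and*
$$b(X^{(N)})\to\int\nabla h\,dp,\qquad N^{-2}\log Z_h(X^{(N)})\to\tfrac12\Lambda_h(S).$$

*Proof.* We first identify the law of $x_{12}$ under $\widetilde P$. By (2.5) and $\mathbb E|x_{12}|^2\le2d$, we have $\mathbb E\exp(c_2|x_{12}|^2)\le C$, with $c_2>0$ depending only on $d$. Pass to a subsequence along which this law converges to some $p$, and $b$ converges. Integrals of continuous functions of quadratic growth then converge as well.

By permutation invariance, $\mathbb Ex_{12}$ is the expected average of the off-diagonal entries of $\sqrt NW$, which is $O(N^{-1/2})$. In the same way,
$$\mathbb E\,(x_{12})_j\overline{(x_{12})_k}=\frac N{N-1}\Big(\operatorname{tr}X_jX_k^*-\mathbb E\,(W_j)_{11}\overline{(W_k)_{11}}\Big).$$
The entry $(W_j)_{11}$ has mean $\operatorname{tr}X_j$, and variance $O(1/N)$ by (2.5). So the right side tends to $S_{jk}$. When $\beta=2$, the law $p$ is also invariant under multiplication by $i$. Thus $p\in\mathcal P(S)$.

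For small $c$, (3.2) shows that $e^{-g(x_{12})}$ is uniformly integrable under $\widetilde P$. Hence the law of $x_{12}$ under $\widetilde P^\circ$, and so under $P^\circ$, converges to a multiple of $e^{-h+\langle\lim b,\cdot\rangle}p$. By Lemma 4.2 this limit is Gaussian. It is equivalent to $p$, so its support is the affine hull of the support of $p$, which is the support of $\gamma_S$. Therefore
$$p=e^{h+Q}\gamma_S$$
for a real polynomial $Q$ of degree at most two. For every $p'\in\mathcal P(S)$,
$$\int h\,dp'-\operatorname{KL}(p'\mid\gamma_S)=-\operatorname{KL}(p'\mid p)-\int Q\,d\gamma_S .$$
So $p$ is the unique maximizer in (1.1), and no passage to a subsequence was needed. Lemma 3.3(i) now gives the limit of $b$.

Next, apply this to $th$ for $0<t\le1$. Let $p_t$ be the maximizer, and let $P_t$ be the corresponding measure $P$. Put $f_N(t)=N^{-2}\log Z_{th}(X^{(N)})$. By (3.3), Jensen's inequality and Lemma 3.3(ii),
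$$f_N(t')-f_N(t)=N^{-2}\log\mathbb E_{P_t}e^{(t'-t)H_h(W)}+o(1)\ge\frac{t'-t}2\int h\,dp_t+o(1).$$
The functions $f_N$ are convex, uniformly Lipschitz, and vanish at $0$. We have just shown that any limit point of $(f_N)$ has subgradient $\frac12\int h\,dp_t$ at $t$. By (1.1), the same is true of the convex function $t\mapsto\frac12\Lambda_{th}(S)$, which is also Lipschitz and vanishes at $0$. The two functions have the same derivative almost everywhere on $[0,1]$, so they agree at $t=1$. ∎

**Proof of Theorem 1.3.** By §2.1 we may replace $L_N$ by $Z_h$, take $R=1$, and assume that $h$ is smooth with bounded third derivatives. If the convergence were not uniform, it would fail along a sequence $X^{(N)}$ for which $S(X^{(N)})$ converges. This contradicts Lemma 4.3 and the continuity of $\Lambda_h$. ∎

**Proof of Corollary 1.6.** The microstate spaces are invariant under conjugation. Relative to Lebesgue measure, $\mathbb Q_N$ has density $(N/2\pi)^{dN^2/2}\exp(-\frac N2\sum_j\operatorname{Tr}X_j^2)$. By definition,
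$$\chi_R(\tau)=\inf_{n,\delta}\limsup_N\Big(N^{-2}\log\operatorname{vol}\Gamma_R(\tau;n,\delta)+\tfrac d2\log N\Big).$$
For $n\ge2$, the quantities $\operatorname{tr}X_j^2$ and $S(X)$ are within $O(\delta)$ of their values at $\tau$ throughout $\Gamma_R(\tau;n,\delta)$. Now apply Theorem 1.3 and (2.3). ∎

## 5. The rate functions

In this section $w(z)=|z|\,(|z|-R)_+$. For a normal matrix $X$, let $X^\flat$ be obtained by projecting each eigenvalue onto the disc $\{|z|\le R\}$. Then
$$R\|X-X^\flat\|_1+\|X-X^\flat\|_2^2=N\int w\,d\mu_X,\qquad |z|^2\le4R^2+2w(z).\tag{5.1}$$
In the proofs of Theorems 1.4(i) and 1.5, $o(1)$ denotes a quantity which tends to zero when $N\to\infty$ and then $\delta\to0$.

### 5.1. Self-adjoint matrices

**Proof of Theorem 1.4(i).** Smoothing $h$ and renormalizing $\nu$ changes $J$, and the normalized logarithm of every probability, by an arbitrarily small amount. So we may assume that Lemma 4.3 applies. Put $s=s(\mu)$, and note that $s\le R^2$.

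When $\beta=1$, we first recentre the entries. Subtracting a constant $y$ from the off-diagonal entries changes $W$ by a matrix of rank one plus a matrix of norm $O(N^{-1/2})$. This does not affect the rate. It replaces $h$ by
$$h^y(x)=h(x+y)-xy-y^2/2 .$$
The function $y\mapsto\Lambda_{h^y}(s)$ is continuous, and tends to $-\infty$ at infinity because $\varepsilon<1$. Let $y$ be a maximum point, and let $p$ be the maximizer in (1.1) for $h^y$. Then $y$ also maximizes $y'\mapsto\int h^{y'}dp$, and hence $\int(h^y)'\,dp=0$. From now on we write $h$ for $h^y$.

By (1.2), for either value of $\beta$ and $s>0$,
$$\Lambda_h(s)=\tfrac\beta2(s-1-\log s)-J(s).\tag{5.2}$$

Suppose that $\operatorname{dist}(\mu_X,\mu)<\delta$. Then $S(X^\flat)=s+o(1)$. By Lemma 4.3 and our choice of $y$, we also have $b(X^\flat)=o(1)$, uniformly in such $X$. Apply Theorem 1.3 to $X^\flat$, and Corollary 3.4 with $Y=X-X^\flat$. Together with (2.2) and (5.1), this gives, for small $c$,
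$$\Big|N^{-2}\log L_N(X)-\tfrac12\Lambda_h(s)\Big|\le\tfrac18\int w\,d\mu_X+o(1).$$

Integrate against $\mathbb Q_N$, and use (2.6) with the potentials $V(x)=\frac\beta4x^2\pm\frac18w(x)$. Since $\int w\,d\mu=0$, the upper and lower bounds agree. The rate at $\mu$ is
$$\tfrac\beta4\int x^2d\mu-\tfrac\beta2\Sigma(\mu)-\tfrac{3\beta}8-\tfrac12\Lambda_h(s).$$
By (5.2) this is $I(\mu)$. ∎

**Proof of Theorem 1.4(ii).** The function $\mu\mapsto\Lambda_h(s(\mu))$ is bounded and continuous on the probability measures on $[-R,R]$. The claim follows from Theorem 1.3, (2.6) on $[-R,R]$, Varadhan's lemma and (1.2). ∎

**Proof of Theorem 1.4(iii).** Write $\nu=e^{-U}dx$, and let $v$ be its variance. Let $\sigma_a$ be the centred semi-circle law of variance $a$. Fix an integer $n$ and a number $a>0$.

Fix a typical realization of an infinite symmetric array $(y_{ij})$ with zero diagonal and independent entries of law $\nu$. Define the deterministic matrix
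$$M_{uv}=N^{-1/2}\,y_{\lceil u/n\rceil,\lceil v/n\rceil}.$$
By Wigner's theorem, $\mu_M\to(1-\frac1n)\delta_0+\frac1n\sigma_{nv}$. Let $G$ be a GOE matrix with law $\mathbb Q_N$. The spectral measure of $M+\sqrt a\,G$ then converges in probability to the compactly supported measure
$$\mu_n=\sigma_a\boxplus\big((1-\tfrac1n)\delta_0+\tfrac1n\sigma_{nv}\big).$$

By the law of large numbers, the relative entropy of the law of $M+\sqrt a\,G$ with respect to that of $W$ is $N^2(E_a+o(1))$, where
$$E_a=-\tfrac14\log(2\pi ea)+\tfrac12\int U\,d(\nu*\gamma_a).$$
The diagonal contributes only $O(N)$. For any probability measures $\mathbb P,\mathbb P'$ and any event $B$,
$$\mathbb P'(B)\log\frac1{\mathbb P(B)}\le\operatorname{KL}(\mathbb P'\mid\mathbb P)+\log2 .$$
So the left side of (iii) at $\mu_n$ is at least $-E_a$.

The measures $\mu_n$ are centred, have variance $a+v$, and converge weakly to $\sigma_a$ as $n\to\infty$. The functional $\Sigma$ is upper semicontinuous on sets of bounded second moment, and $\Sigma(\sigma_a)=\frac12\log a-\frac14$. As $J\ge0$, we get $\liminf_nI(\mu_n)\ge\frac14\log(v/a)$. Hence
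$$\liminf_{n\to\infty}I(\mu_n)-E_a\ge\tfrac12\Big(\tfrac12\log(2\pi ev)-\int U\,d(\nu*\gamma_a)\Big).$$
As $a\to0$, the integral tends to the differential entropy of $\nu$. This is strictly less than $\frac12\log(2\pi ev)$, because $\nu$ is not Gaussian. So $I(\mu_n)>E_a$ for $a$ small and then $n$ large. ∎

### 5.2. The circular law

**Proof of Theorem 1.5.** Write $A=(X_1+iX_2)/\sqrt2$ with $X_1,X_2$ Hermitian. The map $x_{uv}\mapsto(a_{uv},a_{vu})$ is a real isometry. So $(X_1,X_2)$ is an $\varepsilon$-regular tuple with $\beta=2$ and $h=k(a_{uv})+k(a_{vu})$. In particular $b=0$.

Put $s=\operatorname{tr}AA^*-|\operatorname{tr}A|^2$ and $\rho'=\operatorname{tr}A^2-(\operatorname{tr}A)^2$. These numbers determine the covariance matrix $S(A)$ of the tuple, whose eigenvalues are $s\pm|\rho'|$. Formula (1.2) reads
$$\Lambda(s,\rho'):=\Lambda_h(S(A))=2(s-1)-\log(s^2-|\rho'|^2)-J_1(s,\rho').\tag{5.3}$$

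Under $\mathbb Q_N$, the matrix $A$ is a Ginibre matrix. By the Schur decomposition [19, Ch. 6], it is unitarily conjugate to $D+T$. Here $D$ is diagonal and carries the log-gas with potential $|z|^2$. The matrix $T$ is independent of $D$ and strictly upper triangular, with independent complex Gaussian entries of variance $1/N$.

The variable $t=\operatorname{tr}TT^*$ has a gamma law, with rate function
$$\psi(t)=t-\tfrac12-\tfrac12\log2t$$
at speed $N^2$. Given $t$, the matrix $T$ is uniform on a sphere of radius $\sqrt{tN}$ in $\mathbb R^{N(N-1)}$. We work on the event $\operatorname{dist}(\mu_D,\mu)<\delta$.

*The range $t\in[\frac14,1]$.* Let $T^\flat$ be obtained by truncating the singular values of $T$ at $R$. Let $N\theta$ be the squared Hilbert–Schmidt distance from $T$ to the set of matrices of norm at most $R/2$. Since $x(x-R)_+\le(x-R/2)_+^2$ for $x\ge0$,
$$R\|T-T^\flat\|_1+\|T-T^\flat\|_2^2\le N\theta .$$

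The covariance matrix of $D^\flat+T$ has parameters $(s(\mu)+t+o(1),\,\rho+o(1))$, and its eigenvalues are at least $t\ge\frac14$. It differs from the covariance matrix of $D^\flat+T^\flat$ by at most $C\theta$. The square roots of these two matrices therefore also differ by at most $C\theta$.

Apply Theorem 1.3 and Corollary 3.4 at $D^\flat+T^\flat$, with $3R$ in place of $R$. Using (2.2), (2.3) and (5.1), we get
$$\Big|N^{-2}\log L_N(D+T)-\tfrac12\Lambda(s(\mu)+t,\rho)\Big|\le\tfrac12\int w\,d\mu_D+C\varepsilon R\,\theta+o(1).\tag{5.4}$$

Before conditioning on $t$, both $T+T^*$ and $i(T-T^*)$ are GUE matrices with the diagonal removed. So, given $t\le1$, we have $\|T\|\le3\le R/2$ with probability tending to one, and then $\theta=0$. Concentration on the sphere now gives
$$\mathbb Q_N(\theta>r\mid t)\le2e^{-c_3N^2r}$$
with an absolute constant $c_3>0$. As $\varepsilon R$ is small, the conditional expectations of $\exp(\pm C\varepsilon RN^2\theta)$ are bounded above and away from zero.

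We integrate (5.4) over $D$ using (2.6), with $V=|z|^2\pm\frac12w$, and over $t$ by Laplace's method. This range contributes the rate
$$\int|z|^2d\mu-\Sigma(\mu)-\tfrac34+\inf_{1/4\le t\le1}\big\{\psi(t)-\tfrac12\Lambda(s(\mu)+t,\rho)\big\}.\tag{5.5}$$

*The other values of $t$.* Outside $[\frac14,1]$ we have $\psi(t)\ge c_4(1+t)$ for an absolute $c_4>0$, while $\psi(\frac12)=0$. Since $\nabla h(0)=0$, Taylor's formula and (2.2) give, for large $N$,
$$N^{-2}\log L_N(D+T)\le\tfrac12h(0)+C\varepsilon(R^2+t)+\tfrac12\int w\,d\mu_D+o(1).$$
By (2.3), we also have $|\Lambda(s(\mu)+t,\rho)-h(0)|\le C\varepsilon(R^2+t)$. So for small $c$, these values of $t$ do not lower the rate (5.5), and the infimum there may be taken over all $t>0$. Substituting (5.3) in (5.5) gives the formula in the theorem. ∎

## 6. Concluding Remarks

**Remark 6.1.** In Theorem 1.3 the entry law acts only through a function of the covariance of the tuple. For a complex Wigner matrix and its transpose, this covariance corresponds to the cumulants $\kappa_2(w,w)$ and $\kappa_2(w,w^t)$ of [14]. For one real matrix with centred entries of variance one, the quadratic term of $J$ at $s=1$ is $(s-1)^2/(2k_4+4)$. Here $k_4$ is the fourth cumulant of an entry, which is the infinitesimal cumulant $\kappa_4'$ of [14].

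**Remark 6.2.** Let $\nu$ be real, non-Gaussian and $\varepsilon$-regular, with $\varepsilon$ small. Let $R_*(\nu)$ be the supremum of the $R$ for which the conclusion of Theorem 1.4(i) holds. We have shown that
$$\sqrt{c/\varepsilon}\le R_*(\nu)<\infty .$$
In the example behind the upper bound, a small fraction of the eigenvectors align with the coordinate structure in order to reproduce $\nu$. We have not determined the rate in that phase, nor shown that it exists there. Our method also requires a density, so it does not cover discrete entries.
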